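\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage{mathrsfs,amssymb}
\usepackage[width=6.4in,height=8.5in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ac}{\mathscr{A}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Ic}{\mathscr{I}}
\newcommand{\Mc}{\mathscr{M}}
\newcommand{\Oc}{\mathscr{O}}
\newcommand{\Pc}{\mathscr{P}}
\newcommand{\Sc}{\mathscr{S}}
\newcommand{\dbar}{\overline\partial}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\id}{\mathrm{id}}

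\begin{document}

\title[Approximation of currents by curves on complete intersections]
{Approximation of positive closed currents by curves on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Demailly's approximation conjecture in bidimension $(1,1)$ on every smooth complete intersection of multidegree $(d_1,\ldots,d_c)$ and dimension at least $6\sum d_a^2$: each positive closed current of this bidimension is a weak limit of effective algebraic $1$-cycles. On hypersurfaces the cycles can be taken to be multiples of smooth complete intersection curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This introduction has four parts. We recall the approximation problem and the earlier work on it, state our approximation theorems, and then state the retraction theorem from which they follow. The last part gives the plan of the article.

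\subsection{Background}

Let $X$ be a projective manifold of dimension $n$. We write $[Z]$ for the current of integration along a cycle $Z$, and $d^c=\frac{1}{2\pi i}(\partial-\dbar)$. An \emph{effective cycle} is a finite combination of subvarieties with nonnegative real coefficients.

Demailly \cite{D82} asked whether every strongly positive closed current of bidimension $(p,p)$ on $X$, with class in the real span of the rational Hodge classes, is a weak limit of effective $p$-cycles. He showed that this would imply the Hodge conjecture, and he proved it for $p=n-1$, extending a theorem of Lelong \cite{Le}. Babaee and Huh \cite{BH} found a counterexample with $p=2$ and $n=4$, and Adiprasito and Babaee \cite{AB} found one for each pair with $2\leq p\leq n-2$. These examples rest on the Hodge index theorem (see also \cite{Ba}), which puts no constraint on curves. They leave open the case $p=1$.

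The positive results in higher codimension concern wedge products of $(1,1)$-currents \cite{DS,CM}. Given line bundles $L_1,\ldots,L_m$ on $X$, let $\Ac^p(L_1,\ldots,L_m)$ be the set of currents
\[
p^{-m}[s_1=0]\wedge\ldots\wedge[s_m=0],\qquad s_k\in H^0(X,L_k^p),
\]
where the divisors intersect properly. Coman, Marinescu and Nguy\^en \cite[Theorem 1.1]{CMN} approximate $c_1(L_1,h_1)\wedge\ldots\wedge c_1(L_m,h_m)$ by such currents, for big line bundles and positively curved metrics whose singularities are in general position. An Ahlfors current, a foliation cycle, or the $(n-1)$-st power of a balanced metric does not come with such a factorization. We know of no result in the literature that treats all positive closed currents of bidimension $(1,1)$ on a projective manifold of dimension at least three.

\subsection{Approximation results}

Let $V=\C^{N+1}$ and let $\omega$ be the Fubini-Study form on $\P^N$, normalized so that $\int_C\omega=\deg C$ for curves $C$. For an algebraic set $X\subset\P^N$, let $\Pc(X)$ be the cone of positive closed currents of bidimension $(1,1)$ on $\P^N$ with support in $X$. If $X$ is smooth, these are the positive closed currents of bidimension $(1,1)$ on $X$. We put $\|T\|=\langle T,\omega\rangle$, and we denote by $\Cc(X)\subset\Pc(X)$ the weak closure of the set of effective $1$-cycles of $X$.

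Let $X=\{F_1=\ldots=F_c=0\}$ be a complete intersection of dimension $n=N-c$, where $F_a$ is a form of degree $d_a\geq2$. Let $X_\sing$ be the set of points of $X$ where the differentials $dF_a$ are linearly dependent. Our main result is the following.

\begin{theorem}\label{T:main1}
Assume that $X$ is smooth and
\[
n\geq6(d_1^2+\ldots+d_c^2),
\]
or, more generally, that $X_\sing$ has codimension at least $6(d_1^2+\ldots+d_c^2)$ in $X$. Then every positive closed current of bidimension $(1,1)$ on $X$ is a weak limit of effective $1$-cycles of $X$; that is, $\Cc(X)=\Pc(X)$.
\end{theorem}

No genericity is required of $X$, and no regularity of the current. On hypersurfaces, the currents considered in \cite{CMN} already suffice.

\begin{theorem}\label{T:main2}
Let $X$ be a smooth hypersurface of degree $d\geq2$ and dimension $n\geq6d^2$, and let $L=\Oc_X(1)$. For every positive closed current $T$ in the class $c_1(L)^{n-1}$ there are integers $p_j\nearrow\infty$ and smooth connected curves $C_j\subset X$, each cut out transversally by $n-1$ sections of $L^{p_j}$, such that
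\[
p_j^{1-n}[C_j]\to T\quad\text{weakly on }X.
\]
In particular, $\bigcup_p\Ac^p(L,\ldots,L)$ is dense in the set of positive closed currents in this class.
\end{theorem}

Since $H^{2n-2}(X,\R)=\R$, the condition on the class is only a normalization. Theorem \ref{T:main1} has two consequences. The first makes no mention of equations. The second is an analogue of Kleiman's criterion for forms that are not closed.

\begin{corollary}\label{C:degree}
If $X\subset\P^N$ is a connected submanifold with $\dim X\geq6(\deg X)^2$, then $\Cc(X)=\Pc(X)$.
\end{corollary}

\begin{corollary}\label{C:dual}
Let $X$ be smooth and as in Theorem \ref{T:main1}. For a smooth real $2$-form $\theta$ on $X$, the following are equivalent:
\begin{itemize}
\item[(i)] there is $\varepsilon>0$ such that $\int_C\theta\geq\varepsilon\deg C$ for all algebraic curves $C\subset X$;
\item[(ii)] there is a real $1$-form $\alpha$ such that $\theta+d\alpha$ is positive on every complex tangent line.
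\end{itemize}
\end{corollary}

Up to the factor $6$, the range in Theorem \ref{T:main1} is the range $\sum d_a^2\leq N$ of the Tsen-Lang theorem over surfaces and of rational simple connectedness \cite{dJS}. We do not settle the case of an arbitrary projective manifold, or even of an arbitrary Fano complete intersection; see Remark \ref{R:range}. Holomorphic curves in rationally simply connected varieties \cite{BW}, and more generally in rationally connected ones \cite{DGX}, can be approximated by algebraic curves uniformly on compact sets. Those theorems do not control the area of the rest of the algebraic curve, and that area is the main difficulty here.

\subsection{A retraction result}

Suppose that a current on $X$ has been approximated by curves of $\P^N$. These curves have to be pushed into $X$. Projecting them linearly to $\P^n$ and lifting them to $X$ multiplies the degree by $\deg X$, and the extra sheets survive in the limit. A smooth hypersurface of degree at least three has no nonzero holomorphic vector fields with which to move them. We show that, nevertheless, each equation of $X$ can be imposed with an arbitrarily small loss.

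Consider forms $F_1,\ldots,F_k$ of degrees $d_a\geq2$, set $q=\sum_{a\leq k}d_a^2$, and assume:
\begin{itemize}
\item[(R)] if $G$ is a nontrivial linear combination of forms $F_a$ of the same degree, then $\{dG=0\}$ has codimension at least $6q$ in $V$.
\end{itemize}
Put $X_0=\P^N$ and $X_j=\{F_1=\ldots=F_j=0\}$. We write $F=F_k$, $d=d_k$, and
\[
U_\varepsilon=\{[x]\in\P^N:\ |F(x)|<\varepsilon\|x\|^d\}.
\]

\begin{theorem}\label{T:main3}
Assume {\rm(R)}. For all $0<\eta<1/2$ and $\tau>0$ there is $\varepsilon>0$ with the following property. For every irreducible curve $D\subset X_{k-1}$ there are a number $\kappa>0$, a smooth connected projective surface $S$, and morphisms $\pi:S\to D$ and $\phi:S\to X_{k-1}$, such that $\phi(S)\not\subset X_k$ and the divisor $Z=\phi^*\{F=0\}$ satisfies:
\begin{itemize}
\item[(i)] $\pi_*[Z]\leq\kappa[D]$;
\item[(ii)] $\|\phi_*[Z]\|\leq(1+\eta)\kappa\deg D$;
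\item[(iii)] $\displaystyle\int_{Z\cap\{\dist(\pi,\phi)<\tau\}}\pi^*\omega\geq(1-\eta)^2\kappa\int_{D\cap U_\varepsilon}\omega$.
\end{itemize}
\end{theorem}

Thus $\kappa^{-1}\phi_*[Z]$ is a cycle of $X_k$, its mass exceeds $\deg D$ by a factor at most $1+\eta$, and it follows most of the part of $D$ that lies near $X_k$. It is essential that $\varepsilon$ does not depend on $D$.

The surface $S$ is swept out by rational curves of large degree $e$ through the points of $D$. When the point is near $X_k$, almost all of the $de$ intersections of its rational curve with $\{F=0\}$ cluster near that point. The estimate (ii) requires these curves to be given by a solution of small height of a system of equations over $\C(D)$. We obtain them as lines in a family of rational \emph{surfaces}. The second variable leaves about $e^2$ free coefficients, and this is what makes the height small enough.

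\subsection{Organization of the article}

Section \ref{S:RiA} derives the approximation results from Theorem \ref{T:main3} and from the case of projective space. Two tools are prepared next: a dimension bound for spaces of polynomial maps in Section \ref{S:dim}, and an existence lemma for solutions of small height in Section \ref{S:height}. They are combined in Section \ref{S:main3} to prove Theorem \ref{T:main3}. Section \ref{S:PN} treats projective space, using \cite{CMN} on an auxiliary manifold.

\section{Retraction implies approximation}\label{S:RiA}

We argue by induction on the number of equations. The induction starts from the next statement, which is proved in Section \ref{S:PN}.

\begin{theorem}\label{T:PN}
Every current in $\Pc(\P^N)$ is a weak limit of positive multiples of irreducible algebraic curves.
\end{theorem}

The inductive step is the following.

\begin{proposition}\label{P:step}
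Assume {\rm(R)}. Then $\Pc(X_k)\cap\Cc(X_{k-1})\subset\Cc(X_k)$. Moreover, if $T\in\Pc(X_k)$ is a limit of multiples of irreducible curves of $X_{k-1}$, then $T$ is a limit of multiples of currents $\phi_*[Z]$ as in Theorem \ref{T:main3}.
\end{proposition}

\begin{proof}
Let $T\in\Pc(X_k)$, $\|T\|=1$, be a limit of effective cycles of $X_{k-1}$. Fix $\eta$, and let $\varepsilon_l$ be given by Theorem \ref{T:main3} for $\tau=1/l$. The open set $U_{\varepsilon_l}$ contains the support of $T$. Hence we can choose, among the given cycles, a sequence $T_l=\sum_ia_{li}[D_{li}]\to T$ such that $T_l\wedge\omega$ has mass at least $1-1/l$ on $U_{\varepsilon_l}$. Apply Theorem \ref{T:main3} to each $D_{li}$ and put
\[
\mathcal T_l=\sum_i\frac{a_{li}}{\kappa_{li}}\,(\pi_{li},\phi_{li})_*[Z_{li}].
\]
These are positive closed currents on $\P^N\times\P^N$, of bounded mass by (i) and (ii). Let $\mathcal T$ be a limit point and let $p_1,p_2$ be the projections. Then $p_{1*}\mathcal T\leq T$, while $T'':=p_{2*}\mathcal T$ belongs to $\Cc(X_k)$ and $\|T''\|\leq1+\eta$.

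By (iii), the measure $\mathcal T\wedge p_1^*\omega$ gives mass at least $(1-\eta)^2$ to every closed neighborhood of the diagonal $\Delta$, hence to $\Delta$. The current $\mathbf 1_\Delta\mathcal T$ is closed by the Skoda-El Mir theorem. By the support theorem it is the direct image of a positive closed current $T'$ on $\Delta\simeq\P^N$ (see \cite[Chapter III]{D12}). Both projections of $\mathbf 1_\Delta\mathcal T$ equal $T'$, so
\[
T'\leq T,\qquad T'\leq T'',\qquad\|T'\|\geq1-2\eta.
\]
Therefore $T-T''$ is the difference of two positive currents of masses at most $2\eta$ and $3\eta$. Letting $\eta\to0$ gives the first assertion. For the second, note that each $\mathcal T_l$ then has a single term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main1}]
Let $G$ be a nontrivial combination of forms $F_a$ of the same degree. The cone $W=\{dG=0\}$ lies in $\{G=0\}$ by Euler's identity, and $X$ is defined by $G$ and $c-1$ other forms. These $c-1$ forms cut $W$ in a subset of the cone over $X_\sing$. Hence $\dim W\leq\dim X_\sing+c$, where $\dim\emptyset=-1$, and so $\codim W>n-\dim X_\sing$. It follows that $F_1,\ldots,F_k$ satisfy (R) for every $k\leq c$.

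A current $T\in\Pc(X)$ lies in $\Cc(X_0)$ by Theorem \ref{T:PN}. By Proposition \ref{P:step} it lies successively in $\Cc(X_1),\ldots,\Cc(X_c)$.
\end{proof}

For Theorem \ref{T:main2} we use a variant of Cayley's classical construction with cones and monoids.

\begin{lemma}\label{L:cone}
Let $\Gamma\subset\P^N$ be irreducible of dimension $p$, $1\leq p<N$, and let $\eta>0$. There are $N-p$ hypersurfaces which intersect properly in a cycle $m\Gamma+R$, where $R$ is effective and $\deg R\leq\eta\,m\deg\Gamma$.
\end{lemma}

\begin{proof}
We use descending induction on $p$, the case $p=N-1$ being clear. Choose coordinates $[x':y]$ such that the projection from $[0:1]$ maps $\Gamma$ finitely and birationally onto its image $\Gamma_0$. The cone $\Gamma'$ over $\Gamma_0$ has dimension $p+1$ and the same degree as $\Gamma$. By induction there is a proper intersection $m'\Gamma'+R'$ with $\deg R'/m'$ as small as we wish. We may assume that $\Gamma'$ is not a component of $R'$.

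Let $A$ be the homogeneous coordinate ring of $\Gamma_0$. The ring of $\Gamma'$ is the polynomial ring $A[y]$. The ring of $\Gamma$ is $A[\bar y]$, where $\bar y$ is integral over $A$ and lies in its field of fractions. Choose a nonzero homogeneous $b\in A$ with $bA[\bar y]\subset A$. Then $b\,(y-\bar y)^l$ is a nonzero element of $A[y]$ of degree $l+\deg b$, and it vanishes to order at least $l$ along $\Gamma$. For large $l$ it lifts to a form on $\P^N$ which vanishes on no component of $R'$. Cutting $m'\Gamma'+R'$ with this form gives an effective cycle of degree $(l+\deg b)(m'\deg\Gamma+\deg R')$ which contains $m'l\,\Gamma$. Now take $l$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main2}]
By the projection formula, a nonzero current $\phi_*[Z]$ is a multiple of $[\Gamma\cdot X]$, where $\Gamma=\phi(S)$ is an irreducible surface not contained in $X$. By Theorem \ref{T:PN} and Proposition \ref{P:step}, it is enough to treat $T=[\Gamma\cdot X]/\deg\Gamma$.

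Apply Lemma \ref{L:cone} to $\Gamma$. If $\gamma$ is a general automorphism of $\P^N$, the cycle $m\,\gamma\Gamma\cdot X+\gamma R\cdot X$ is a proper intersection of $N-2=n-1$ hypersurface sections of $X$. Proper intersection cycles vary continuously. So, after division by $m\deg\Gamma+\deg R$, this cycle is close to $T$ when $\eta$ is small and $\gamma$ is near the identity. Raising the equations to suitable powers gives them a common, arbitrarily large degree. A small general perturbation then makes their common zero set smooth and connected, by Bertini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:degree}]
We may assume that $X$ spans $\P^N$ and, by Theorem \ref{T:PN}, that its codimension $c$ is positive. Then $c<\deg X$, so $N\geq2c\deg X$. By \cite{BEL}, a submanifold satisfying this inequality is a complete intersection. Its degrees satisfy $\sum d_a^2\leq\prod d_a^2=(\deg X)^2$, so Theorem \ref{T:main1} applies.
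\end{proof}

\begin{proof}[Proof of Corollary \ref{C:dual}]
Stokes' theorem shows that (ii) implies (i). For the converse we use Sullivan's duality argument \cite{Su}. By (i) and Theorem \ref{T:main1}, the compact convex set of positive currents of bidimension $(1,1)$ and mass one does not meet the closed convex cone $\{T:\ dT=0,\ \langle T,\theta\rangle\leq0\}$. The Hahn-Banach theorem gives a smooth $2$-form $\theta'$ which is positive on the first set and nonpositive on the second. On closed currents we then have $\theta'=\lambda\theta$ for some $\lambda\geq0$, and testing on a curve shows that $\lambda>0$. Hence $\theta'/\lambda-\theta$ is exact.
\end{proof}

\section{Dimension of spaces of polynomial maps}\label{S:dim}

For $K\geq0$, let $\Mc_K$ be the vector space of polynomial maps $f:\C^2\to V$ of degree at most $K$. Put
\[
B_K=\{f\in\Mc_K:\ F_1\circ f=\ldots=F_k\circ f=0\},\qquad
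b_K=(N+1)\binom{K+2}{2}-\sum_{a=1}^k\binom{d_aK+2}{2}.
\]
Thus $b_K$ is the expected dimension of $B_K$.

\begin{proposition}\label{P:dim}
If {\rm(R)} holds, then $\dim B_K\leq b_K$ for all $K\geq0$.
\end{proposition}

Statements of this kind for hypersurfaces are due to Browning and Yamagishi \cite{BY} and Mishra \cite{Mi}. The latter also announces work of Hase-Liu in a range quadratic in the degree. We need systems of forms and a bound that does not depend on $K$, so we give a direct proof. It combines the standard degeneration of the Veronese surface to a union of planes with Birch's device of restricting to a diagonal \cite{Bi}.

\begin{proof}
Write $f=\sum f_\alpha z^\alpha$, where $f_\alpha\in V$ and $\alpha$ runs over the lattice points of the triangle $\Delta_K=\{\alpha_1,\alpha_2\geq0,\ \alpha_1+\alpha_2\leq K\}$.

\smallskip\noindent\emph{Step 1: degeneration.}
The lines on which $\alpha_1$, $\alpha_2$ or $\alpha_1+\alpha_2$ is an integer triangulate $\Delta_K$. Fix $a$ and a lattice point $\gamma\in\Delta_{d_aK}$. The point $\gamma/d_a$ lies in the relative interior of a unique cell $\sigma$, which is a vertex, an edge or a triangle. Hence $\gamma=\sum k_\beta\beta$, where $\beta$ runs over the vertices of $\sigma$ and the $k_\beta$ are positive integers with sum $d_a$.

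Let $w(\alpha)=\alpha_1^2+\alpha_2^2+(\alpha_1+\alpha_2)^2$. A sum of squares of $d_a$ integers with given sum is minimal exactly when the integers differ by at most one. So among all ways of writing $\gamma$ as a sum of $d_a$ lattice points, the one above is the only one that minimizes the total value of $w$.

Now replace $f_\alpha$ by $s^{w(\alpha)}f_\alpha$ and let $s\to0$. After division by a power of $s$, the coefficient of $z^\gamma$ in $F_a\circ f$ tends to
\[
G_{a,\gamma}=\text{the coefficient of }\prod s_\beta^{k_\beta}\text{ in }F_a\Big(\sum_{\beta\in\sigma}s_\beta f_\beta\Big).
\]
All these equations are homogeneous. By semicontinuity of dimension, it suffices to show that each irreducible component $W$ of $\{G_{a,\gamma}=0\text{ for all }a,\gamma\}$ has codimension at least the number of equations.

Order the lattice points lexicographically, and assign $G_{a,\gamma}$ to the last vertex of $\sigma$. Let $P(\alpha)$ be the set of neighbors of $\alpha$ which precede it. Then $P(\alpha)$ has at most three elements, and each point lies in at most three of the sets $P(\alpha)$. The point $\alpha$ is the last vertex of at most three edges and two triangles. So the number $q_\alpha$ of equations assigned to it satisfies
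\[
q_\alpha\leq\sum_a\Big(1+3(d_a-1)+2\binom{d_a-1}{2}\Big)=q.
\]
These equations involve only the $f_\beta$ with $\beta\in I(\alpha):=\{\alpha\}\cup P(\alpha)$.

In the function field of $W$, let $N+1-c_\alpha$ be the transcendence degree of the coordinates of $f_\alpha$ over those of the preceding $f_\beta$. Then $c_\alpha\geq0$ and $\codim W=\sum c_\alpha$. Moreover, the closure $W_\alpha$ of the projection of $W$ to $V^{I(\alpha)}$ satisfies
\begin{equation}\label{e:proj}
\codim W_\alpha\leq c_\alpha+\sum_{\beta\in P(\alpha)}c_\beta.
\end{equation}
We have to prove that $\sum c_\alpha\geq\sum q_\alpha$.

\smallskip\noindent\emph{Step 2: if $c_\alpha<q_\alpha$, then}
\begin{equation}\label{e:bad}
2c_\alpha+\sum_{\beta\in P(\alpha)}c_\beta\geq6q.
\end{equation}
Choose $c_\alpha+1$ of the equations assigned to $\alpha$, and call them $G_i$. Take a general point of $W$ and freeze the preceding $f_\beta$. The $G_i$ then vanish on a subvariety of $V$ of codimension $c_\alpha$ through $f_\alpha$. So their gradients $\nabla_\alpha G_i$ with respect to $f_\alpha$ are linearly dependent. This shows that $W_\alpha$ lies in the union of the sets
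\[
Z_\lambda=\Big\{\sum\lambda_i\nabla_\alpha G_i=0\Big\}\subset V^{I(\alpha)},\qquad\lambda\in\P^{c_\alpha}.
\]
By \eqref{e:proj}, it is enough to check that $\codim Z_\lambda\geq6q$ for each $\lambda$.

Let $d'$ be the largest degree of a $G_i$ with $\lambda_i\neq0$. Keeping only the terms with $\deg G_i=d'$ defines a cone $Z'_\lambda$, and $\dim Z_\lambda\leq\dim Z'_\lambda$. Restrict to the subspace $\{f_\beta=t_\beta v:\ v\in V\}$, where $t=(t_\beta)$ is general. There $\nabla_\alpha G_{a,\gamma}$ equals a positive constant times $t_\alpha^{-1}\prod t_\beta^{k_\beta}\,\nabla F_a(v)$. For fixed $a$, different $\gamma$ give different monomials in $t$. Hence $Z'_\lambda$ meets this subspace in the critical locus of a nontrivial combination of the $F_a$ of degree $d'$. By (R), this intersection has codimension at least $6q$ in the subspace. Since $Z'_\lambda$ is a cone, $\codim Z'_\lambda\geq6q$. This proves \eqref{e:bad}.

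\smallskip\noindent\emph{Step 3: summation.}
If $c_\alpha<q_\alpha$, then \eqref{e:bad} gives
\[
\sum_{\beta\in P(\alpha)}(c_\beta-q_\beta)^+\geq6q-2c_\alpha-3q\geq3(q_\alpha-c_\alpha).
\]
Sum over all such $\alpha$. Each $\beta$ occurs at most three times, so $\sum(c_\beta-q_\beta)^+\geq\sum(q_\alpha-c_\alpha)^+$. This is the required inequality.
\end{proof}

\section{Solutions of small height over curves}\label{S:height}

The next lemma is a form of Tsen's theorem with control of the height. Its proof is the function field version of one half of Zhang's inequalities on successive minima \cite{Zh}. The equations need not intersect properly, and the genus of the curve plays no role.

\begin{lemma}\label{L:height}
Let $E$ be a vector bundle of rank $r$ on a smooth connected projective curve $C$, and let $Q<r$. For $1\leq i\leq Q$, let $\sigma_i:E\to\mathcal N_i$ be a morphism to a line bundle which is homogeneous of degree $j_i\geq1$ on the fibers. Put $t_i=\deg\mathcal N_i/j_i$. Suppose that $s\in\R$ satisfies
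\[
s\leq\min_it_i\qquad\text{and}\qquad\sum_{i=1}^Qt_i+(r-Q)s<\deg E.
\]
Then there are a finite morphism $\varpi:C'\to C$ from a smooth connected curve and a line subbundle $\ell\subset\varpi^*E$ such that all $\sigma_i$ vanish on $\ell$ and $\deg\ell>s\deg\varpi$.
\end{lemma}

\begin{proof}
Let $\P(E)$ be the bundle of lines in $E$, let $\xi=c_1(\Oc(1))$, and let $\Phi$ be the class of a fiber. Then $\xi^r=-\deg E$, and $\sigma_i$ is a section of a line bundle of class $j_i(\xi+t_i\Phi)$. For a cycle $W$ of dimension $w$ and $0\leq h\leq Q$, set
\[
I_h(W)=\xi^w\cdot W+\Big(\sum_{i>h}t_i+(w-Q+h)s\Big)\,\xi^{w-1}\cdot\Phi\cdot W.
\]
We construct irreducible subvarieties $W_h$, dominating $C$ and of dimension at least $r-h$, such that $\sigma_1,\ldots,\sigma_h$ vanish on $W_h$ and $I_h(W_h)<0$. By hypothesis we can take $W_0=\P(E)$.

Let $h<Q$. If $\sigma_{h+1}$ vanishes on $W_h$, take $W_{h+1}=W_h$. Then $I_{h+1}(W_h)\leq I_h(W_h)$ because $s\leq t_{h+1}$. Otherwise $\sigma_{h+1}$ cuts out an effective divisor $W'$ on $W_h$, and $I_{h+1}(W')=j_{h+1}I_h(W_h)<0$. Components of $W'$ contained in fibers contribute positively, since $\xi$ is ample on the fibers. So some component dominating $C$ has $I_{h+1}<0$, and we take it as $W_{h+1}$.

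For $h=Q$ we obtain $(\xi+s\Phi)^w\cdot W_Q<0$, where $w=\dim W_Q\geq1$. By Kleiman's theorem \cite[Theorem 1.4.9]{La}, $\xi+s\Phi$ is not nef on $W_Q$. Choose a curve in $W_Q$ on which it has negative degree. This curve is not contained in a fiber. Let $C'$ be its normalization and let $\ell$ be the pullback of $\Oc(-1)$.
\end{proof}

\section{Retraction of curves onto a hypersurface section}\label{S:main3}

In this section we prove Theorem \ref{T:main3}. We assume (R) and fix $\eta$.

For $f\in\Mc_e$, write $f=f_0+f_1+\ldots+f_e$ with $f_i$ homogeneous of degree $i$. Denote the $(N+1)(i+1)$ coefficients of $f_i$ by $f_{il}$. The torus $(\C^*)^2$ acts on $\Mc_e$ by $((s,t)f)(z)=sf(tz)$. A polynomial $P$ on $\Mc_e$ has \emph{type} $(a,j)$, where $j\geq1$, if $P((s,t)f)=s^at^jP(f)$. Its \emph{slope} is then $a/j$. For example, the $j+1$ coefficients of the part of degree $j$ of $F_a\circ f$ have type $(d_a,j)$. Put
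\[
r=(N+1)\sum_{i=1}^e(i+1),\qquad\Lambda=(N+1)\sum_{i=1}^e\frac{i+1}{i},\qquad m=\lceil(1-\eta)de\rceil.
\]

\begin{proposition}\label{P:system}
If $e$ is large enough, there are polynomials $P_1,\ldots,P_Q$ on $\Mc_e$, with $Q<r$ and with slopes $\mu_i\geq1/e$, such that:
\begin{itemize}
\item[(a)] $\displaystyle\sum_{i=1}^Q\mu_i+(r-Q)\frac{1-\eta}{e}<\Lambda$;
\item[(b)] if $f$ is a nonconstant common zero of the $P_i$ with $f_0\neq0$ and $[f_0]\in X_{k-1}$, then
\[
F_a\circ f=0\ \text{ for }a<k,\qquad F\circ f=F(f_0)+O(|z|^m),\qquad F\circ f\not\equiv0.
\]
\end{itemize}
\end{proposition}

\begin{proof}
The polynomials come in two groups. The first consists of the coefficients of degrees $1\leq j\leq d_ae$ of $F_a\circ f$ for $a<k$, and the coefficients of degrees $1\leq j<m$ of $F\circ f$. Their slopes are at least $1/e$, and they give the first two conclusions of (b). The number of nonconstant coefficients of $F\circ f$ that we have left free is
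\begin{equation}\label{e:g}
g=\sum_{j=m}^{de}(j+1)\geq\eta(1-\eta)d^2e^2.
\end{equation}

The second group will exclude the nonconstant elements of $B_e$ with $f_0\neq0$. These form the torus-invariant strata
\[
B_K^\circ=\{f\in B_K:\ f_0\neq0,\ f_K\neq0\},\qquad1\leq K\leq e.
\]
By Proposition \ref{P:dim}, $\dim B_K^\circ\leq b_K$. Note that $b_0=N+1-k>0$ and
\begin{equation}\label{e:diff}
b_K-b_{K-1}=(N+1)(K+1)-\sum_{a=1}^k\ \sum_{\lceil j/d_a\rceil=K}(j+1)\geq(N+1-q)(K+1)\geq0.
\end{equation}
Let $\mathcal L_K$ be the linear span of the monomials
\[
f_{il}^{\,Ke!/i}\,f_{0l'}^{\,e!-Ke!/i},\qquad K\leq i\leq e.
\]
Its elements have type $(e!,Ke!)$ and slope $1/K$, and they have no common zero on $B_{K'}^\circ$ for $K'\geq K$. Choose successively $b_1$ general elements of $\mathcal L_1$, and $b_K-b_{K-1}$ general elements of $\mathcal L_K$ for $K=2,\ldots,e$. The first $b_K$ of them cut $B_K^\circ$ in a set of dimension at most zero. This set is invariant under scaling, so it is empty. This gives the last conclusion of (b).

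It remains to count. By \eqref{e:diff}, $Q=r+b_0-g$, which is less than $r$ for large $e$. Using \eqref{e:diff} again,
\[
\sum_{i=1}^Q\mu_i-\Lambda=b_0+\sum_{a=1}^k\sum_{j=1}^{d_ae}(j+1)\Big(\frac{d_a}{j}-\frac{1}{\lceil j/d_a\rceil}\Big)-\sum_{j=m}^{de}(j+1)\frac dj.
\]
In the double sum, each of the $d_a$ terms with $\lceil j/d_a\rceil=K$ equals $(j+1)(d_aK-j)/(jK)$, which is at most $2d_a/K$. So the double sum is at most $2q(1+\log e)$. The last sum is at least $g/e$. Therefore
\begin{equation}\label{e:key}
\sum_{i=1}^Q\mu_i+(r-Q)\frac{1-\eta}{e}-\Lambda\leq b_0+2q(1+\log e)-\frac{\eta g}{e}.
\end{equation}
By \eqref{e:g}, the right-hand side is negative for large $e$.
\end{proof}

We fix such an $e$ and such polynomials, and we let $\Sc$ be the set of maps $f$ as in (b). Choose $M\geq de/\eta$ pairwise non-proportional nonzero vectors $\zeta_1,\ldots,\zeta_M\in\C^2$, and let $\tau>0$. We say that an index $h$ is \emph{good} for $f\in\Sc$ if the polynomial $z\mapsto F(f(z\zeta_h))$ is not identically zero and has at least $m$ roots $z$, counted with multiplicity, such that
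\[
f(z\zeta_h)\neq0\qquad\text{and}\qquad\dist\big([f(z\zeta_h)],[f_0]\big)<\tau.
\]
This condition is invariant under the torus, and it is open by Hurwitz's theorem.

\begin{lemma}\label{L:good}
There is $\varepsilon>0$ such that every $f\in\Sc$ with $[f_0]\in U_\varepsilon$ has at least $(1-\eta)M$ good indices.
\end{lemma}

\begin{proof}
Every torus orbit in $\Sc$ meets the compact set $\Sc_1\subset\Sc$ defined by $\|f_0\|=1$ and $\sum_{i\geq1}\|f_i\|^2=1$. Let $f\in\Sc_1$ with $F(f_0)=0$. By (b), $F\circ f$ has a nonzero homogeneous part, and this part vanishes at no more than $de\leq\eta M$ of the $\zeta_h$. For every other $h$, the polynomial $F(f(z\zeta_h))$ is nonzero and has a root of order at least $m$ at $z=0$. So $h$ is good.

Thus the open subset of $\Sc_1$ where the conclusion holds contains $\{F(f_0)=0\}$. By compactness it contains $\{|F(f_0)|<\varepsilon\}$ for some $\varepsilon>0$.
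\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main3}]
Let $\varepsilon$ be given by Lemma \ref{L:good}, and let $D\subset X_{k-1}$ be an irreducible curve. Choose a finite morphism $C\to D$ from a smooth connected curve such that the pullback $L$ of $\Oc(1)$ has degree divisible by $e!$. Then $L=L_0^{e!}$ for some line bundle $L_0$. The map $C\to\P^N$ is given by a nowhere vanishing section $x$ of $L\otimes V$. Let $\delta=\deg L$.

\smallskip\noindent\emph{Step 1: a family of polynomial maps.}
Let
\[
E=\bigoplus_{i=1}^e\big(L_0^{e!/i}\big)^{\oplus(N+1)(i+1)}.
\]
It has rank $r$ and degree $\Lambda\delta$. For $t\in C$ and $v=(v_{il})\in E_t$, define $f^v\in L_t\otimes\Mc_e$ by
\[
f^v_0=x(t),\qquad f^v_{il}=(v_{il})^i\quad(i\geq1).
\]
Then $f^{sv}(z)=f^v(sz)$ for $s\in\C$. If $P$ has type $(a,j)$, then $v\mapsto P(f^v)$ is a morphism $E\to L^a$, homogeneous of degree $j$ on the fibers.

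By Proposition \ref{P:system}(a), we can apply Lemma \ref{L:height} to these morphisms, with $t_i=\mu_i\delta$ and $s=(1-\eta)\delta/e$. We replace $C$ by the resulting cover and keep the notation $L,E,x,\delta$. We obtain a line subbundle $\ell\subset E$ with
\begin{equation}\label{e:lambda}
\lambda:=\deg\ell>(1-\eta)\delta/e
\end{equation}
such that $f^v\in\Sc$ for every nonzero $v\in\ell_t$, in any trivialization of $L_t$. The torus orbit of $f^v$ depends only on $t$.

Let $\nu$ be the degree of $C\to D$, so that $\delta=\nu\deg D$, and put $\kappa=de\nu$. By Lemma \ref{L:good} and averaging over the indices, there is an index $h$ such that the open set $O\subset C$ where $h$ is good satisfies
\begin{equation}\label{e:O}
\int_Ox^*\omega\geq(1-\eta)\,\nu\int_{D\cap U_\varepsilon}\omega.
\end{equation}
The right-hand side is positive, because $D$ meets the hypersurface $\{F=0\}$.

\smallskip\noindent\emph{Step 2: the surface.}
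Let $S_0=\P(\ell\oplus\Oc_C)$ be the compactification of the total space of $\ell$. Denote by $\sigma_0$ the zero section, by $\sigma_\infty$ the section at infinity, and by $\Phi$ the class of a fiber. Then $\sigma_0^2=\lambda>0$ and $\sigma_0\equiv\sigma_\infty+\lambda\Phi$.

The map $v\mapsto f^v(\zeta_h)$ is polynomial of degree at most $e$ on the fibers of $\ell$. Its components are therefore sections of $\Oc(e\sigma_\infty)\otimes L$ on $S_0$, a line bundle of class
\[
H=e\sigma_0+(\delta-e\lambda)\Phi.
\]
They do not all vanish, and by Proposition \ref{P:system}(b) they define a rational map $S_0\dashrightarrow X_{k-1}$. Let $\phi:S\to X_{k-1}$ be a resolution of this map by point blow-ups, and let $\pi:S\to C\to D$ be the projection. Since $O\neq\emptyset$, we have $\phi(S)\not\subset X_k$.

\smallskip\noindent\emph{Step 3: the estimates.}
Let $A=\phi^*c_1(\Oc(1))$, so that $Z\equiv dA$. The class $A$ is nef, and $H-A$ is effective on $S$. Hence $Z\cdot\Phi\leq dH\cdot\Phi=de$, which gives (i).

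The class $H'=e\sigma_0+(\delta-e\lambda)^+\Phi$ is nef and $H'-H$ is effective. So by \eqref{e:lambda},
\[
A^2\leq A\cdot H'\leq H\cdot H'=e\delta+e(\delta-e\lambda)^+\leq(1+\eta)e\delta.
\]
Since $\|\phi_*[Z]\|=dA^2$ and $de\delta=\kappa\deg D$, this gives (ii).

Finally, for $t\in O$ the divisor $Z$ meets the fiber over $t$ in at least $m$ points, counted with multiplicity, at which $\dist(\pi,\phi)<\tau$. So the left-hand side of (iii) is at least $m\int_Ox^*\omega$. Now (iii) follows from \eqref{e:O} and $m\geq(1-\eta)de$.
\end{proof}

\begin{remark}\label{R:range}
Condition (R) is used only through Proposition \ref{P:dim} and the inequality $q\leq N$. If $X_k\neq\emptyset$, the bound $\dim B_K\leq b_K$ for all $K$ forces $q\leq N$, because $B_K$ contains all products of a scalar polynomial with a vector over $X_k$. So the method cannot go beyond the range $q\leq N$. With one variable in place of two, the number $g$ would be only linear in $e$, and the term $\eta g/e$ in \eqref{e:key} would not dominate.
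\end{remark}

\section{Approximation on projective space}\label{S:PN}

It remains to prove Theorem \ref{T:PN}. For a connected projective manifold $M$, let $\Ic(M)$ be the weak closure of the set of nonnegative multiples of irreducible curves. Direct images by morphisms preserve these sets.

We use the following special case of \cite[Theorem 1.1]{CMN}, which goes back to \cite{SZ,DS}. If $\Theta_1,\ldots,\Theta_{\dim M-1}$ are K\"ahler forms with rational classes, then their product is a limit of normalized proper intersections of very ample divisors. After a small general perturbation these intersections are irreducible, by Bertini's theorem. Adding a small multiple of a Hodge form, we conclude that
\begin{equation}\label{e:CMN}
\Theta_1\wedge\ldots\wedge\Theta_{\dim M-1}\in\Ic(M)
\end{equation}
whenever the $\Theta_i$ are smooth closed semipositive $(1,1)$-forms with rational classes.

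Identify $\P^1$ with a round sphere of area one by an embedding $\iota:\P^1\to\R^3$. In this section $\omega$ is its area form. Let $Y=(\P^1)^N\subset\R^{3N}$, with the product K\"ahler form $\omega_Y$. On a Riemann surface, pointwise norms refer to the conformal metric with a given area form $\mu$. We write $|du|$ for the operator norm and $|\dbar u|$ for the Hilbert-Schmidt norm, and $J$ for all complex structures.

We first approximate a current by maps that are nearly holomorphic.

\begin{lemma}\label{L:nearly}
Let $T\neq0$ be a positive closed current of bidimension $(1,1)$ on $Y$. There are compact connected Riemann surfaces $\Sigma_j$ with smooth area forms $\mu_j$, smooth maps $u_j:\Sigma_j\to Y$ with $|du_j|\leq1$, and integers $m_j\geq1$, such that
\[
\frac{1}{m_j}u_{j*}[\Sigma_j]\to T,\qquad\int_{\Sigma_j}\mu_j=O(m_j),\qquad\int_{\Sigma_j}|\dbar u_j|^2\mu_j=o(m_j).
\]
\end{lemma}

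\begin{proof}
As a current in $\R^{3N}$, $T$ is a normal cycle. By Wirtinger's inequality its mass is $\mathbf M(T)=\langle T,\omega_Y\rangle$. Federer's approximation theorem \cite[4.2.24]{Fe} gives polyhedral chains $P_j\to T$, supported within distance $1/j$ of $Y$, with
\[
\mathbf M(P_j)+\mathbf M(\partial P_j)\leq\mathbf M(T)+1/j.
\]
By lower semicontinuity of mass, $\mathbf M(P_j)\to\mathbf M(T)$ and $\mathbf M(\partial P_j)\to0$. We may perturb the coefficients so that $m_jP_j$ has integer coefficients for some $m_j$.

Write $m_jP_j$ as a sum of oriented triangles of a simplicial complex, with repetitions and without cancellation. Glue oppositely oriented copies of each edge in pairs, as far as possible. This gives a compact oriented surface with boundary and a piecewise linear map of it to $\R^{3N}$. We compose this map with the nearest point projection onto $Y$. The result has area at most $m_j(\mathbf M(T)+o(1))$ and boundary length $o(m_j)$.

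Since $Y$ is compact and simply connected, every Lipschitz loop in $Y$ bounds a Lipschitz disc of area at most a constant times its length. Cap off the boundary loops in this way, join the components by thin tubes, and smooth the map. We obtain closed connected oriented surfaces $\Sigma_j$ and smooth maps $u_j$, of area at most $m_j(\mathbf M(T)+o(1))$, with $m_j^{-1}u_{j*}[\Sigma_j]\to T$.

Add a small Riemannian metric to the pullback of the metric of $Y$. Give $\Sigma_j$ the complex structure and the area form $\mu_j$ of the resulting metric. Then $|du_j|\leq1$ and $\int\mu_j\leq m_j(\mathbf M(T)+o(1))$. For a unit tangent vector $v$,
\[
|du_j(Jv)-J\,du_j(v)|^2\leq2-2\,u_j^*\omega_Y/\mu_j.
\]
Since $\int u_j^*\omega_Y=m_j(\mathbf M(T)+o(1))$, integration gives the last assertion.
\end{proof}

Next we thicken the graph of a nearly holomorphic map to a K\"ahler form. Fix a K\"ahler form
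\[
\Omega=\omega(x)+\omega(z)+dd^c\psi(x,z)
\]
on $\P^1\times\P^1$. The constants below depend only on $\Omega$.

\begin{lemma}\label{L:kahler}
Let $\Sigma$ be a compact connected Riemann surface with area form $\mu$, let $u:\Sigma\to\P^1$ be smooth with $|du|\leq1$, and let $\delta>0$. There are a K\"ahler form $\Theta$ with rational class on $\Sigma\times\P^1$ and a smooth function $\rho>0$ on $\Sigma$ such that:
\begin{itemize}
\item[(a)] $\int\rho^2\mu\leq C\int(|\dbar u|^2+\delta^2)\mu$;
\item[(b)] the components of $\Theta-(u\times\id)^*\Omega$ of degree $0$, $1$, $2$ along $\Sigma$ are bounded by $C\min(1,\rho)$, $C\rho$, $C(\rho+\rho^2)$ respectively.
\end{itemize}
\end{lemma}

\begin{proof}
We have no control of the second derivatives of $u$, so we first correct $u$ as a map to $\R^3$. The $\R^3$-valued $1$-form
\[
\beta=d^c(\iota\circ u)-u^*d^c\iota
\]
satisfies $|\beta|\leq C|\dbar u|$. Let $\chi:\Sigma\to\R^3$ be the smooth solution of $dd^c\chi-\chi\mu=d\beta$. Pairing the equation with $\chi$ and integrating by parts gives
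\[
\int(|\chi|^2+|d\chi|^2)\mu\leq C\int|\beta|^2\mu.
\]
So (a) holds for $\rho=(|\chi|^2+|d\chi|^2+|\dbar u|^2+\delta^2)^{1/2}$. The map $w=\iota\circ u-\chi$ satisfies $dd^cw=u^*dd^c\iota-\chi\mu$. Hence
\begin{equation}\label{e:w}
|w-\iota\circ u|+|dw-u^*d\iota|+|d^cw-u^*d^c\iota|+|dd^cw-u^*dd^c\iota|\leq C\rho.
\end{equation}

Extend $\psi$ radially in the first variable and multiply it by a radial cutoff with values in $[0,1]$. This gives a smooth function $\psi(y,z)$ with compact support in $\R^3\times\P^1$, such that $\omega+dd^c_z\psi(y,\cdot)\geq c\,\omega$ for all $y$ and some $c>0$. Define a closed $(1,1)$-form on $\Sigma\times\P^1$ by
\[
\Theta'=u^*\omega+\omega(z)+dd^c\big(\psi(w,z)\big).
\]
With subscripts denoting derivatives in $y$, the chain rule gives
\[
dd^c\big(\psi(w,z)\big)=\sum_i\psi_i\,dd^cw^i+\sum_{i,l}\psi_{il}\,dw^i\wedge d^cw^l+\sum_i\big(dw^i\wedge d^c_z\psi_i+d_z\psi_i\wedge d^cw^i\big)+dd^c_z\psi.
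\]
The form $(u\times\id)^*dd^c\psi$ is given by the same expression, with $w,dw,d^cw,dd^cw$ replaced by $\iota\circ u,u^*d\iota,u^*d^c\iota,u^*dd^c\iota$. So \eqref{e:w} shows that $\Theta'$ satisfies (b).

Let $v=(v_1,v_2)$ be tangent to $\Sigma\times\P^1$. Since $\Omega$ is K\"ahler, after decreasing $c$ we have
\[
(u\times\id)^*\Omega(v,Jv)\geq c|v_2|^2-C|\dbar u|\,|v_1|\,(|v_1|+|v_2|).
\]
Fix a small constant $\rho_0>0$. Where $\rho\leq\rho_0$, this inequality and (b) give
\[
\Theta'(v,Jv)\geq\tfrac c2|v_2|^2-C\rho|v_1||v_2|-C\rho|v_1|^2.
\]
Where $\rho>\rho_0$, the lower bound on $\omega+dd^c_z\psi$ and (b) give
\[
\Theta'(v,Jv)\geq c|v_2|^2-C\rho|v_1||v_2|-C\rho^2|v_1|^2.
\]
Hence there is a constant $C_0$ such that $\Theta=\Theta'+C_1(\rho+\rho^2)\mu$ is K\"ahler for all $C_1\geq C_0$. Choose $C_1\in[C_0,C_0+1]$ so that $C_1\int(\rho+\rho^2)\mu$ is rational. Then $\Theta$ has rational class and still satisfies (b).
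\end{proof}

\begin{proof}[Proof of Theorem \ref{T:PN}]
By averaging over automorphisms of $\P^N$ close to the identity, we may assume that the current is a smooth form. It is then the direct image of a smooth positive closed form $T$ under the finite map $Y\to\operatorname{Sym}^N\P^1=\P^N$. So it suffices to prove that $T\in\Ic(Y)$.

Take $\Sigma_j,\mu_j,u_j,m_j$ from Lemma \ref{L:nearly}. Apply Lemma \ref{L:kahler}, with $\delta=1/j$, to each of the $N$ components of $u_j$. Let $\rho_j$ be the sum of the resulting functions. By (a) and the Cauchy-Schwarz inequality,
\[
\int_{\Sigma_j}(\rho_j+\rho_j^2)\mu_j=o(m_j).
\]
Pull the $i$-th K\"ahler form back to $\Sigma_j\times Y$ by $(t,z)\mapsto(t,z_i)$, and call the result $\Theta_{ji}$. By \eqref{e:CMN}, the direct image $R_j$ of $\Theta_{j1}\wedge\ldots\wedge\Theta_{jN}$ on $Y$ belongs to $\Ic(Y)$.

Let $\mathcal K=\bigwedge_i\Omega(x_i,z_i)$ on $Y\times Y$. For a test form $\varphi$ on $Y$, put $\varphi_{\mathcal K}(x)=\int_{z\in Y}\mathcal K(x,z)\wedge\varphi(z)$. When we expand $\Theta_{j1}\wedge\ldots\wedge\Theta_{jN}\wedge\varphi(z)$, every nonzero term has total degree two along $\Sigma_j$. So Lemma \ref{L:kahler}(b) gives
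\[
\langle R_j,\varphi\rangle=\int_{\Sigma_j}u_j^*\varphi_{\mathcal K}+O\Big(\int_{\Sigma_j}(\rho_j+\rho_j^2)\mu_j\Big)=m_j\big(\langle T,\varphi_{\mathcal K}\rangle+o(1)\big).
\]
Therefore the current $\varphi\mapsto\langle T,\varphi_{\mathcal K}\rangle$ belongs to $\Ic(Y)$.

Finally, in homogeneous coordinates on the two factors of $\P^1\times\P^1$, take
\[
\Omega=\tfrac12\,dd^c\log\big(|x_0z_1-x_1z_0|^2+\varepsilon\|x\|^2\|z\|^2\big)
\]
and let $\varepsilon\to0$. These K\"ahler forms converge to the diagonal of $\P^1\times\P^1$, so $\mathcal K$ converges weakly to the diagonal of $Y\times Y$. Since $T$ is smooth, $\langle T,\varphi_{\mathcal K}\rangle\to\langle T,\varphi\rangle$. Hence $T\in\Ic(Y)$.
\end{proof}

\end{document}
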